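\documentclass{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand\BR{\mathbb{R}}
\newcommand\BX{\mathbb{X}}
\newcommand\cD{\mathcal{D}}
\newcommand\cG{\mathcal{G}}
\newcommand\cL{\mathcal{L}}
\newcommand\cR{\mathcal{R}}
\newcommand\cT{\mathcal{T}}
\newcommand\frp{\mathfrak{p}}
\newcommand\frk{\mathfrak{k}}
\newcommand\vep{\varepsilon}
\newcommand\e{\mathrm{e}}
\newcommand\wrt{\,\mathrm{d}}
\newcommand\Rm{\mathrm{Rm}}
\newcommand\Dom{\operatorname{Dom}}
\newcommand\ad{\operatorname{ad}}
\newcommand\dv{\operatorname{div}}
\newcommand\norm[2]{\Vert #1\Vert_{#2}}
\newcommand\jr{\langle r\rangle}

\title[Higher order Riesz transforms]
{Higher order Riesz transforms \\ on complete Riemannian manifolds}
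\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, on an arbitrary complete Riemannian manifold, the Riesz transforms of all orders are bounded on every $L^p$, $1<p<\infty$, as soon as they are bounded on $L^2$. More precisely, we determine, up to endpoints, all pairs $(d,p)$ such that an $L^q$ bound for the transform of order $m\geq 2$ forces an $L^p$ bound for the transform of order $d$. Applications include dimension-free estimates of every order on noncompact symmetric spaces, and a classification of the cocompact manifolds whose higher order Riesz transforms are bounded.
\end{abstract}

\maketitle

\section{Introduction}

Suppose that $M$ is a complete connected Riemannian manifold, with covariant derivative $\nabla$ and nonnegative Laplace--Beltrami operator $\cL$. This paper is concerned with the \emph{Riesz transforms}
$$
\cR_c^d=\nabla^d(\cL+c)^{-d/2},
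$$
where $d$ is a positive integer and $c\geq 0$. We write $\cR^d$ for $\cR^d_0$. Our aim is to describe how their $L^p$ boundedness depends on $d$ and $p$, with no assumption on the curvature, the injectivity radius, the volume growth or the heat kernel of $M$.

The case $d=1$ is the subject of a question of R.~Strichartz \cite{Str} and of a large literature; see \cite{B,CD,ACDH}. The operator $\cR^1$ is always bounded on $L^2$, and R.~Chen, R.~Jiang, B.~Li and H.-Q.~Li \cite{CJLL} have recently proved that it is always bounded on $L^p$ for $1<p\leq 2$. For $p>2$ this is false \cite{CD,CCH}; recent sufficient conditions may be found in \cite{CDLY,H}. The case $d=2$ has been studied under various curvature assumptions \cite{GP,CCT,MMPV}.

The known results for general $d$ require strong control of the geometry. On a noncompact symmetric space $\cR^d$ is bounded on $L^p$ for all $p$ in $(1,\infty)$, by work of J.-Ph.~Anker \cite{A}. G.~Mauceri, S.~Meda and M.~Vallarino \cite{MMV} obtained the corresponding estimates on Hardy type spaces. Both proofs use precise kernel estimates, and the lack of such estimates on more general manifolds is singled out in \cite{MMV} as the obstacle to going further. For manifolds with pointwise bounds on the curvature and its derivatives see \cite{Lo,Yo,MMV2,MMPV}.

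We show that in the $L^p$ theory kernel estimates can be dispensed with altogether. In the summary below, and throughout, the exponents $p$ and $q$ lie in $(1,\infty)$, and $p'$ is conjugate to $p$.
\begin{enumerate}
\item[(i)]
The set of the points $(d,1/p)$ for which $\cR_c^d$ is bounded on $L^p$ is convex, in the natural sense. If $m\geq 2$ and $\cR_c^m$ is bounded on $L^q$, then $\cR_c^d$ is bounded on $L^p$ provided that
\begin{equation}\label{f: range}
dp<mq \qquad\text{and, when $d\geq 3$,}\qquad (d-2)\,p'<(m-2)\,q'.
\end{equation}
\item[(ii)]
If infinitely many of the $\cR_c^m$ are bounded, each on some $L^{q}$, then \emph{every} $\cR_c^d$ is bounded on \emph{every} $L^p$. This happens if and only if the curvature tensor satisfies a family of $L^2$ inequalities.
\item[(iii)]
On noncompact symmetric spaces the $L^p$ norm of $\cR^d$ is bounded by a constant that depends on $d$ and $p$ alone.
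\item[(iv)]
If $M$ has Ricci curvature bounded below, positive injectivity radius and a spectral gap, then all the $\cR^d$ are bounded if and only if the curvature tensor and all its covariant derivatives are bounded. If the isometry group of $M$ is cocompact, then they are all bounded when $M$ has a spectral gap or is the product of a Euclidean space and a compact manifold; in every other case no $\cR^d$ with $d\geq 2$ is bounded on any $L^p$.
\item[(v)]
If either inequality in \eqref{f: range} is strictly reversed, then the implication in (i) fails, with $c=0$, on a complete surface.
\end{enumerate}
Statements (i) and (ii) are Theorems~\ref{t: convex} and~\ref{t: all orders}, statements (iii) and (iv) are Theorems~\ref{t: symmetric} and~\ref{t: geometry}, and (v) follows from Theorem~\ref{t: surface}. We do not settle the cases of equality in \eqref{f: range}, and we do not consider Hardy spaces.

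Two special cases deserve mention. By (i), boundedness on $L^q$ passes from any order to all lower orders. Thus the results of \cite[Section~8]{MMPV} on transforms of order $2\ell$ hold also for the order $2\ell-1$, under the same hypotheses; this question is raised in \cite[Remark~8.2]{MMPV}. By (v), for every $d\geq 3$ and every $p<2$ the transform $\cR^d$ may be bounded on $L^2$ and unbounded on $L^p$. So the theorem of \cite{CJLL} has no analogue for a single transform of order at least three.

The main idea is to interpolate with respect to the order. There is no operator $\nabla^z$ for complex $z$. However, when tensor fields are lifted to the tangent bundle, $\nabla$ is represented by the generator $\cD$ of the geodesic flow. This flow is measure preserving, whatever the geometry of $M$, so that the imaginary powers of $|\cD|$ are bounded on $L^p$ by transference \cite{CW}. We apply Stein's interpolation theorem to a regularisation of the family
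$$
|\cD|^z\,\nabla^k\,(\cL+c)^{-(k+z)/2}.
$$
The use of a flow descends from the method of rotations, as employed by J.~Duoandikoetxea and J.L.~Rubio de Francia \cite{DR}, and from G.~Pisier's proof of Meyer's inequality \cite{P}. To reach the second condition in \eqref{f: range} we use, for $d=2$ only, the obstacle method of Y.~Ouyang, D.~Spector and C.~Stockdale \cite{OSS}, as developed in \cite{CJLL,O,BHV}.

Section~\ref{s: prelim} collects what we need about functions of $\cL$ and the geodesic flow. The general theorems occupy Section~\ref{s: Riesz} and their applications Section~\ref{s: applications}. The counterexamples are in Section~\ref{s: negative}. The letter $C$ stands for a constant whose value may change at each occurrence.

\section{Preliminaries}\label{s: prelim}

\subsection{Functions of the Laplacian}
We denote by $n$ the dimension of $M$, by $\mu$ the Riemannian measure and by $b$ the bottom of the $L^2$ spectrum of $\cL$. Tensors are measured in the Hilbert--Schmidt norm. Fix $c\geq 0$ and set $A=\cL+c$. The semigroup $\e^{-tA}$ is symmetric and sub-Markovian, and $-A_p$ denotes its generator on $L^p$. By \cite{Str}, $C_c^\infty(M)$ is a core for $A_p$, whence $\Dom(A_p)=\{u\in L^p: Au\in L^p\}$. It is also a core for every positive power of $A_2$ \cite{Ch}.

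\begin{definition}
We say that $\cR_c^d$ is \emph{bounded on $L^p$} if
$$
\norm{\nabla^du}{p}\leq N\,\norm{A^{d/2}u}{p}\qquad\forall u\in\Dom(A_p^{d/2})
$$
for some $N$, the derivatives being distributional. We denote by $N(d,p)$ the least such $N$, and set $N(d,p)=\infty$ if there is none. In particular $N(0,p)=1$. The \emph{type set} $\cT$ consists of the points $(d,1/p)$, with $d\geq 0$, for which $N(d,p)<\infty$.
\end{definition}

Let $\Pi$ be the projection onto the kernel of $A$. It is the mean value if $c=0$ and $\mu(M)<\infty$, and vanishes otherwise. The operators below are defined to be $0$ on this kernel. By a theorem of M.~Cowling \cite{Co},
$$
\norm{A^{it}f}{p}\leq C_p\,\e^{2|t|}\,\norm{f}{p}\qquad\forall t\in\BR,
$$
where $C_p$ depends only on $p$. For $0<\vep\leq 1$ and complex $z$ set
$$
\Phi_\vep(z)=A^z\,\e^{-\vep(\log A)^2}
=(4\pi\vep)^{-1/2}\int_\BR \e^{-(t+iz)^2/4\vep}\,A^{it}\wrt t.
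$$
Then $\Phi_\vep$ is an entire function with values in the bounded operators on each $L^p$. Its norm is $O(\e^{2|\operatorname{Im}z|})$ in vertical strips, and
\begin{equation}\label{f: Phi}
\norm{\Phi_\vep(it)f}{p}\leq C_p\,\e^{2|t|}\,\norm{f}{p}
\end{equation}
uniformly in $\vep$. Since $A^s\Phi_\vep(z)=\Phi_\vep(z+s)$ for all $s\geq 0$, the range of $\Phi_\vep(z)$ consists of smooth functions. As $\vep\to 0$, $\Phi_\vep(0)$ tends to $I-\Pi$ strongly on $L^2$, hence on every $L^p$ by \eqref{f: Phi}. It follows that for $d\geq 1$
\begin{equation}\label{f: reduction}
N(d,p)\leq\sup\big\{\norm{\nabla^d\Phi_\vep(-d/2)f}{p}:\ 0<\vep\leq 1,\ f\text{ simple},\ \norm{f}{p}\leq 1\big\}.
\end{equation}
Indeed, a bound for simple functions extends to all $f$ in $L^p$. If $f=A^{d/2}u$, then $\nabla^d\Phi_\vep(-d/2)f=\nabla^d\Phi_\vep(0)u$, which tends to $\nabla^du$ as a distribution.

\subsection{The geodesic flow}
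We endow $TM$ with the measure $\mathrm{d}\mu(x)\wrt\gamma_x(v)$, where $\gamma_x$ is the standard Gaussian probability measure on $T_xM$. The geodesic flow $\phi_t$ is defined for all times, because $M$ is complete. It preserves the Liouville measure and $|v|$, hence also our measure.

Suppose that $F$ assigns to each $(x,v)$ in $TM$ a covariant $k$-tensor at $x$. Define $U_tF(x,v)$ to be the parallel transport of $F(\phi_t(x,v))$ back to $x$ along the geodesic. Then $U_t$ is a strongly continuous group of isometries of the $L^p$ space of such sections. We regard a tensor field $T$ on $M$ as a section independent of $v$; this does not change its $L^p$ norm. The velocity of a geodesic is parallel, so that for smooth $T$
$$
\frac{\mathrm{d}^j}{\mathrm{d}t^j}\,U_tT=U_t\,\cD^jT,
\qquad\text{where}\qquad
\cD^jT(x,v)=\nabla^jT(x)(v,\dots,v,\,\cdot\,).
$$
For a Schwartz function $\sigma(\xi)=\int_\BR\kappa(t)\,\e^{it\xi}\wrt t$ we set
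$$
S[\sigma]=\int_\BR\kappa(t)\,U_t\wrt t.
$$
Fix $\chi$ in $C_c^\infty(\BR)$ equal to $1$ near $0$, and set $\chi_l(\xi)=\chi(2^{-l}\xi)-\chi(2^l\xi)$.

\begin{lemma}\label{l: flow}
Let $\sigma$ be a Schwartz function and $T$ a smooth tensor field in $L^{p_0}$.
\begin{enumerate}
\item[(i)]
The norm of $S[\sigma]$ on $L^p$ is at most $C_p\sup_\xi\big(|\sigma(\xi)|+|\xi\sigma'(\xi)|\big)$, where $C_p$ depends only on $p$.
\item[(ii)]
If $\cD^jT$ is in $L^{p_1}$, then $S[(i\xi)^j\sigma]\,T=S[\sigma]\,\cD^jT$.
\item[(iii)]
For every $p$ we have $\norm{\nabla T}{p}\leq\sqrt3\,\liminf_{l\to\infty}\norm{S[i\xi\chi_l]\,T}{p}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is the transference principle of \cite{CW}, whose proof we recall. Denote by $\Lambda$ the norm of $g\mapsto\int\kappa(t)\,g(\cdot+t)\wrt t$ on $L^p(\BR)$. By the Marcinkiewicz--Zygmund theorem, the norm on Hilbert space valued functions is the same. If $\kappa$ is supported in $[-a,a]$, then for every $L>0$
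$$
2L\,\norm{S[\sigma]F}{p}^p
=\int_{TM}\int_{-L}^L\Big|\int\kappa(t)\,U_{s+t}F\wrt t\Big|^p\wrt s
\leq 2(L+a)\,\Lambda^p\,\norm{F}{p}^p,
$$
so that the norm of $S[\sigma]$ is at most $\Lambda$. In general we approximate $\kappa$ in $L^1(\BR)$ by $\kappa(t)(1-|t|/a)_+$. This replaces $\sigma$ by an average of its translates, and does not increase $\Lambda$. Mikhlin's theorem now gives (i).

By Fubini's theorem, for almost every $(x,v)$ the smooth function $g(t)=U_tT(x,v)$ is integrable against $(1+t^2)^{-1}$. Under the assumption in (ii) so is $g^{(j)}$. Hence the identity $\int\kappa\,g^{(j)}=(-1)^j\int\kappa^{(j)}g$ extends from test functions to Schwartz functions $\kappa$, which proves (ii).

For (iii), let $\kappa$ correspond to $\sigma(\xi)=i\xi\chi(\xi)$. Then $\int\kappa=0$, $\int t\kappa(t)\wrt t=1$, and
$$
S[i\xi\chi_l]\,T=2^l\int\kappa(t)\,U_{2^{-l}t}T\wrt t-2^{-l}\int\kappa(t)\,U_{2^lt}T\wrt t.
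$$
The first term tends to $g'(0)=\cD T(x,v)$ almost everywhere. The second has $L^{p_0}$ norm $O(2^{-l})$, hence tends to $0$ almost everywhere. By Fatou's lemma it remains to check that $\norm{\nabla T}{p}\leq\sqrt3\,\norm{\cD T}{p}$. Since $\cD T(x,\cdot)$ is linear,
$$
\int|\cD T|^2\wrt\gamma_x=|\nabla T(x)|^2
\qquad\text{and}\qquad
\int|\cD T|^4\wrt\gamma_x\leq 3\,|\nabla T(x)|^4.
$$
H\"older's inequality yields $|\nabla T(x)|\leq\sqrt3\int|\cD T|\wrt\gamma_x$, and (iii) follows.
\end{proof}

\section{Riesz transforms}\label{s: Riesz}

In this section $M$ is an arbitrary complete connected manifold and $c\geq 0$.

\begin{theorem}\label{t: convex}
The type set has the following properties.
\begin{enumerate}
\item[(i)]
Every point of the convex hull of $\cT$ whose first coordinate is an integer belongs to $\cT$.
\item[(ii)]
Suppose that $m\geq 2$ and that $\cR_c^m$ is bounded on $L^q$. Then $\cR_c^d$ is bounded on $L^p$ for all $d\geq 1$ and $p$ in $(1,\infty)$ that satisfy \eqref{f: range}.
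\end{enumerate}
\end{theorem}

The second theorem requires two more pieces of notation. We write $\Rm\cdot T$ for the pointwise action of the curvature tensor on a tensor field $T$, so that the Ricci identity reads
$$
(\Rm\cdot T)(Y,Z,\,\cdot\,)=\nabla^2T(Y,Z,\,\cdot\,)-\nabla^2T(Z,Y,\,\cdot\,).
$$
We denote by $E_\lambda$ the spectral subspace of $A$ in $L^2$ associated to $[0,\lambda^2]$. Its elements are smooth.

\begin{theorem}\label{t: all orders}
The following conditions are equivalent:
\begin{enumerate}
\item[(i)]
for infinitely many $m$ there exists $q_m$ in $(1,\infty)$ such that $\cR_c^m$ is bounded on $L^{q_m}$;
\item[(ii)]
$\cR_c^d$ is bounded on $L^p$ for every $d$ and every $p$ in $(1,\infty)$;
\item[(iii)]
for every $d$ there exists $C$ such that
$$
\norm{\nabla^du}{2}\leq C\,\lambda^d\,\norm{u}{2}\qquad\forall\lambda>0\quad\forall u\in E_\lambda;
$$
\item[(iv)]
for all $j,k\geq 0$ there exists $C$ such that
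$$
\norm{\nabla^j(\Rm\cdot\nabla^ku)}{2}\leq C\,\lambda^{j+k+2}\,\norm{u}{2}\qquad\forall\lambda>0\quad\forall u\in E_\lambda.
$$
\end{enumerate}
\end{theorem}

The proofs rest on two lemmas. Denote by $N_j(k,p)$ the least $N$ such that
$$
\norm{\cD^j\nabla^ku}{p}\leq N\,\norm{A^{(k+j)/2}u}{p}
$$
for all smooth $u$ in $\Dom(A_p^{(k+j)/2})$. Since $|\cD^jT|\leq|v|^j\,|\nabla^jT|$,
\begin{equation}\label{f: Nj}
N_j(k,p)\leq C_{n,j,p}\,N(k+j,p).
\end{equation}

\begin{lemma}\label{l: key}
Suppose that $k\geq 0$ and $j\geq 2$ are integers, that $p_0$ and $p_1$ are in $(1,\infty)$, and that
$$
\frac1p=\Big(1-\frac1j\Big)\frac1{p_0}+\frac1j\,\frac1{p_1}.
$$
If $N(k,p_0)$ and $N_j(k,p_1)$ are finite, then
$$
N(k+1,p)\leq C\,N(k,p_0)^{1-1/j}\,N_j(k,p_1)^{1/j},
$$
where $C$ depends only on $j$, $p_0$ and $p_1$.
\end{lemma}

\begin{proof}
Fix $\vep$ and $l$. For $f$ simple and integrable, and $0\leq\operatorname{Re}z\leq j$, set
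$$
\sigma_z(\xi)=i\,(\operatorname{sgn}\xi)\,|\xi|^z\,\chi_l(\xi),\qquad
u_z=\Phi_\vep\big(-(k+z)/2\big)f,
$$
and
$$
V_zf=\e^{z^2-1}\,S[\sigma_z]\,\nabla^ku_z.
$$
The support of $\chi_l$ is a compact subset of $\BR\setminus\{0\}$. Hence $S[\sigma_z]$ is an entire family of bounded operators on $L^{p_0}$, of polynomial growth in the strip. Since $A^{k/2}u_z=\Phi_\vep(-z/2)f$ and $N(k,p_0)$ is finite, $z\mapsto\nabla^ku_z$ is entire with values in $L^{p_0}$, of at most exponential growth in the strip. Thus $z\mapsto V_zf$ is analytic and bounded there.

By Lemma~\ref{l: flow}~(i) and \eqref{f: Phi},
$$
\norm{V_{it}f}{p_0}
\leq C\,\e^{-t^2}(1+|t|)\,N(k,p_0)\,\norm{\Phi_\vep(-it/2)f}{p_0}
\leq C\,N(k,p_0)\,\norm{f}{p_0}.
$$
If $z=j+it$, then $A^{(k+j)/2}u_z=\Phi_\vep(-it/2)f$, so that $\cD^j\nabla^ku_z$ is in $L^{p_1}$. Lemma~\ref{l: flow}~(ii) gives
$$
S[\sigma_z]\,\nabla^ku_z=S[(i\xi)^{-j}\sigma_z]\,\cD^j\nabla^ku_z.
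$$
The symbol $(i\xi)^{-j}\sigma_{j+it}$ satisfies Mikhlin's condition with constant $C(1+|t|)$. Therefore
$$
\norm{V_{j+it}f}{p_1}\leq C\,N_j(k,p_1)\,\norm{f}{p_1}.
$$
In both estimates $C$ depends only on $j$, $p_0$ and $p_1$. Stein's interpolation theorem, at $z=1$, shows that
$$
\norm{S[i\xi\chi_l]\,\nabla^ku_1}{p}\leq C\,N(k,p_0)^{1-1/j}\,N_j(k,p_1)^{1/j}\,\norm{f}{p}.
$$
We let $l\to\infty$. By Lemma~\ref{l: flow}~(iii), $\nabla^{k+1}\Phi_\vep(-(k+1)/2)f$ satisfies the same bound, up to a factor $\sqrt3$. We conclude by \eqref{f: reduction}.
\end{proof}

The next lemma is not new in substance. The decomposition is due to H.~Brezis and W.~Strauss \cite{BS}, and its use follows \cite{OSS,CJLL,O} and \cite[Section~3.2]{BHV}, where the starting exponent is $2$.

\begin{lemma}\label{l: order two}
If $\cR_c^2$ is bounded on $L^q$, then it is bounded on $L^p$ for $1<p\leq q$.
\end{lemma}

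\begin{proof}
Set $B=A+\eta$, where $\eta>0$, and $N=2N(2,q)$. The norm of $\nabla^2B^{-1}$ on $L^q$ is at most $N$. Suppose that $f$ is real and in $L^1\cap L^\infty$, and that $\lambda>0$. We claim that
$$
f=Bw+g,\qquad |g|\leq\lambda,\qquad \norm{g}{1}\leq\norm{f}{1},\qquad |g|=\lambda\ \text{ on }\{w\neq 0\},
$$
for some $w$ in $\Dom(A_2)$ and some $g$.

Indeed, set $\vartheta_l(s)=\max(-1,\min(1,ls))$. Minimising the associated convex functional on $W^{1,2}(M)$, we find $w_l$ such that $Bw_l+g_l=f$, where $g_l=\lambda\,\vartheta_l(w_l)$. Pair this equation with $\vartheta_h(w_l)$, note that $\langle Bw_l,\vartheta_h(w_l)\rangle\geq 0$, and let $h\to\infty$. This gives $\norm{g_l}{1}\leq\norm{f}{1}$. Along a subsequence $g_l$ has a weak limit $g$ in $L^2$, and, by local compactness, $w_l$ tends to $w=B^{-1}(f-g)$ almost everywhere. Where $w\neq 0$, $g_l$ tends to $\lambda\operatorname{sgn}w$. The claim follows.

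Now $w$ is in $W^{2,2}_{\mathrm{loc}}$, so $\nabla^2w$ vanishes almost everywhere on $\{w=0\}$. Hence
$$
\mu\big(\{|\nabla^2B^{-1}f|>\lambda\}\big)
\leq\mu\big(\{w\neq 0\}\big)+N^q\lambda^{-q}\,\norm{g}{q}^q
\leq(1+N^q)\,\frac{\norm{f}{1}}{\lambda}.
$$
By the Marcinkiewicz theorem $\norm{\nabla^2u}{p}\leq C\,\norm{(A+\eta)u}{p}$ on $\Dom(A_p)$, with $C$ independent of $\eta$. Let $\eta\to 0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t: convex}]
Suppose that $(k,1/p_0)$ and $(m,1/p_1)$ are in $\cT$, with $m-k\geq 2$. By Lemma~\ref{l: key}, with $j=m-k$, and \eqref{f: Nj}, the point with first coordinate $k+1$ on the segment joining them is in $\cT$. Repeating the argument from that point, we see that all points of the segment with integer first coordinate are in $\cT$. The same holds for vertical segments, by \eqref{f: Phi}, the Riesz--Thorin theorem and \eqref{f: reduction}. Finally, every point of the convex hull lies in a possibly degenerate triangle with vertices in $\cT$, hence on a vertical segment whose endpoints are on the sides of the triangle. This proves (i).

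To prove (ii), observe that \eqref{f: range} forces either $d<m$, or $d=m=2$ and $p<q$. The latter case is Lemma~\ref{l: order two}, so assume that $d<m$. Joining $(m,1/q)$ to the points $(0,1/r)$ with $q\leq r<\infty$, we see that $\cR_c^d$ is bounded on $L^p$ for $q\leq p<mq/d$.

It remains to consider $p<q$. Either by assumption or by what we just proved, $\cR_c^2$ is bounded on $L^q$. By Lemma~\ref{l: order two}, $(2,1/r)$ is in $\cT$ for $1<r\leq q$, and by (i) so is $(1,1/r)$. If $d\geq 3$, we join $(2,1/r)$ to $(m,1/q)$, and obtain the exponents $p$ given by
$$
\frac1{p'}=\frac{m-d}{m-2}\,\frac1{r'}+\frac{d-2}{m-2}\,\frac1{q'},\qquad 1<r\leq q.
$$
These are exactly the $p\leq q$ such that $(d-2)p'<(m-2)q'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t: all orders}]
Given $d$ and $p$, condition \eqref{f: range} holds for all $q$ as soon as $m>\max(dp,\,dp'+2)$. Thus (i) implies (ii). Clearly (ii) implies (iii), and (iii) implies (iv) by the Ricci identity.

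Assume (iv). Recall that on a complete manifold a smooth tensor field $T$ such that $T$ and $\nabla^*\nabla T$ are in $L^2$ satisfies $\norm{\nabla T}{2}^2\leq\norm{T}{2}\norm{\nabla^*\nabla T}{2}$, as one sees by using Lipschitz cutoff functions. Both $\nabla^*\nabla\nabla^du$ and $\nabla^d\cL u$ are traces of $-\nabla^{d+2}u$. Transposing two adjacent indices of $\nabla^{d+2}u$ changes it by $\pm\nabla^j(\Rm\cdot\nabla^ku)$, where $j+k=d$. Therefore
\begin{equation}\label{f: Bochner}
\norm{\nabla^{d+1}u}{2}^2\leq\norm{\nabla^du}{2}\,
\Big(\norm{\nabla^d\cL u}{2}+C\sum_{j+k=d}\norm{\nabla^j(\Rm\cdot\nabla^ku)}{2}\Big).
\end{equation}
Since $\cL$ maps $E_\lambda$ to itself with norm at most $\lambda^2$, (iii) follows by induction on $d$.

Finally, assume (iii). Given $u$ in $\Dom(A_2^{d/2})$, denote by $u_j$ its spectral component in $(4^{j-1},4^j]$. For $j\leq k$ an integration by parts gives
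$$
|\langle\nabla^du_j,\nabla^du_k\rangle|
=|\langle\nabla^*\nabla^du_j,\nabla^{d-1}u_k\rangle|
\leq C\,2^{j-k}\,\big(2^{jd}\norm{u_j}{2}\big)\big(2^{kd}\norm{u_k}{2}\big).
$$
By Schur's test, $\norm{\nabla^d\sum_{|j|\leq J}u_j}{2}\leq C\,\norm{A^{d/2}u}{2}$ uniformly in $J$. The sums tend to $u-\Pi u$. So every $\cR_c^d$ is bounded on $L^2$, and (i) holds.
\end{proof}

\section{Symmetric spaces and manifolds with bounded geometry}\label{s: applications}

\subsection{Noncompact symmetric spaces}
The constant in Lemma~\ref{l: key} does not depend on the manifold. This leads to a uniform version of Anker's theorem, analogous to the dimension-free estimates on $\BR^n$ \cite{St,DR}.

\begin{theorem}\label{t: symmetric}
For every positive integer $d$ and every $p$ in $(1,\infty)$ there exists a constant $C(d,p)$ such that, on every Riemannian symmetric space $\BX$ of the noncompact type,
$$
\norm{\nabla^du}{p}\leq C(d,p)\,\norm{\cL^{d/2}u}{p}\qquad\forall u\in\Dom(\cL_p^{d/2}).
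$$
\end{theorem}

Write $\BX=G/K$, with Cartan decomposition $\frk\oplus\frp$. The metric comes from an invariant bilinear form which is positive on $\frp$ and negative on $\frk$. Let $\{Z_i\}$ and $\{W_a\}$ be corresponding orthonormal bases of $\frp$ and $\frk$. We identify $k$-tensor fields with $K$-equivariant functions $T:G\to\frp^{\otimes k}$, so that $\nabla T=\sum_iZ_i\otimes Z_iT$ \cite[p.~264]{A}. The divergence in the $l$th index is $\dv_lT=\sum_iZ_iT_i$, where $T_i$ is the component of $T$ along $Z_i$ in that index. By a \emph{word of length $m$} we mean a composition of $m$ operators $\nabla$ or $\dv_l$, acting on functions. Every tensor obtained from $\nabla^mu$ by taking traces over disjoint pairs of indices is of the form $wu$ for such a word $w$.

\begin{lemma}\label{l: words}
Set $C_m=1\cdot3\cdots(2m-1)$, with $C_0=1$. For every word $w$ of length $m$
$$
\norm{wu}{2}\leq C_m\,\norm{\cL^{m/2}u}{2}\qquad\forall u\in C_c^\infty(\BX).
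$$
\end{lemma}

\begin{proof}
With the usual notation for restricted roots, $b=|\rho|^2$, and for $H$ in the closed positive Weyl chamber
$$
\sum_a|[W_a,H]|^2=\sum_{\alpha>0}m_\alpha\,\alpha(H)^2\leq(2\rho(H))^2\leq 4b\,|H|^2.
$$
By $K$-invariance the resulting inequality holds on all of $\frp$. Denote by $\ad_lW_a$ the action of $W_a$ on the $l$th index. By equivariance $W_aT=-\sum_l(\ad_lW_a)T$. Thus
\begin{equation}\label{f: K action}
\sum_a|(\ad_lW_a)T|^2\leq 4b\,|T|^2,\qquad\sum_a|W_aT|^2\leq 4bk^2\,|T|^2.
\end{equation}
The Casimir operator $\Omega=-\sum_iZ_i^2+\sum_aW_a^2$ commutes with all the $Z_i$, and agrees with $\cL$ on functions on $\BX$. For $T$ smooth and compactly supported,
$$
\norm{\nabla T}{2}^2=\langle\Omega T,T\rangle+\sum_a\norm{W_aT}{2}^2
$$
and
$$
\norm{\dv_lT}{2}^2=\sum_{i,j}\langle Z_jT_i,Z_iT_j\rangle+\sum_{i,j}\langle[Z_i,Z_j]T_i,T_j\rangle.
$$
The first sum in the last formula is at most $\norm{\nabla T}{2}^2$. The coordinates of $[Z_i,Z_j]$ in the basis $\{W_a\}$ are, up to a common sign, the matrix entries of the $\ad W_a$. Hence the second sum is $\pm\sum_a\langle W_aT,(\ad_lW_a)T\rangle$. By \eqref{f: K action}, if $D$ is $\nabla$ or $\dv_l$, then
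\begin{equation}\label{f: one step}
\norm{DT}{2}^2\leq\langle\Omega T,T\rangle+4bk(k+1)\,\norm{T}{2}^2.
\end{equation}

We argue by induction on $m$. If the estimate holds for $w$, then
$$
Q=(w\cL^{-m/2})^*(w\cL^{-m/2})
$$
is a $G$-invariant operator on $L^2(\BX)$ of norm at most $C_m^2$. The bounded $G$-invariant operators form a commutative algebra, so $Q$ commutes with the spectral projections of $\cL$. Consequently
$$
\langle\Omega wu,wu\rangle=\langle Q\cL^{m/2+1}u,\cL^{m/2}u\rangle\leq C_m^2\,\norm{\cL^{(m+1)/2}u}{2}^2.
$$
Moreover $b\,\norm{wu}{2}^2\leq C_m^2\,\norm{\cL^{(m+1)/2}u}{2}^2$. We apply \eqref{f: one step} to $T=wu$, for which $k\leq m$, and note that $1+4m(m+1)=(2m+1)^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t: symmetric}]
By Wick's formula for Gaussian moments, $\int|\cD^j\nabla^ku|^2\wrt\gamma_x$ is a sum of $C_j$ terms. Each is the inner product of two tensors obtained from $\nabla^{j+k}u$ by taking traces and permuting indices. Lemma~\ref{l: words} and the density of test functions give
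$$
N_j(k,2)\leq C_j^{1/2}\,C_{j+k}.
$$
Suppose that the theorem holds for the order $k$ and all exponents, as it trivially does for $k=0$. Given $p$, choose $j$ so large that the equation $1/p=(1-1/j)/p_0+1/(2j)$ defines an exponent $p_0$ in $(1,\infty)$. Lemma~\ref{l: key} then bounds $N(k+1,p)$ in terms of $k$ and $p$ only.
\end{proof}

\subsection{Two geometric characterisations}
We now decide when the conditions in Theorem~\ref{t: all orders} hold in two classes of manifolds, both of which contain the noncompact symmetric spaces. The sufficiency in (i) below is essentially known \cite{Yo}. Part (ii) is a Riemannian counterpart, with no restriction on the growth, of a theorem of A.F.M.~ter Elst, D.~Robinson and A.~Sikora \cite{ERS} on second order transforms on Lie groups of polynomial growth.

\begin{theorem}\label{t: geometry}
Suppose that $M$ has Ricci curvature bounded below and positive injectivity radius.
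\begin{enumerate}
\item[(i)]
If $b+c>0$, then the conditions in Theorem~\ref{t: all orders} hold if and only if $\nabla^j\Rm$ is bounded for every $j\geq 0$.
\item[(ii)]
Suppose that the isometry group of $M$ acts cocompactly. If $b>0$, or if $M$ is isometric to $\BR^k\times Y$ with $k\geq 0$ and $Y$ compact, then every $\cR^d$ is bounded on every $L^p$. Otherwise $\cR^d$ is unbounded on $L^p$ for all $d\geq 2$ and all $p$ in $(1,\infty)$.
\end{enumerate}
\end{theorem}

\begin{proof}
We shall use two standard consequences of the lower Ricci bound \cite{B,Le}: for $0<t\leq 1$
\begin{equation}\label{f: gradient}
|\nabla\e^{-t\cL}f|\leq C\,\e^{-t\cL}|\nabla f|,\qquad
\norm{\nabla\e^{-t\cL}f}{\infty}\leq C\,t^{-1/2}\norm{f}{\infty}.
\end{equation}

We start with (i). If all the $\nabla^j\Rm$ are bounded, then the sum in \eqref{f: Bochner} is at most $C\sum_{i\leq d}\norm{\nabla^iu}{2}$. Since $E_\lambda=\{0\}$ for $\lambda^2<b+c$, condition (iii) of Theorem~\ref{t: all orders} follows by induction.

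Conversely, suppose that all the $\cR_c^d$ are bounded on $L^2$, and fix $x$ in $M$. The constants below do not depend on $x$. By \cite{AC}, a ball of fixed radius about $x$ carries harmonic coordinates $y^1,\dots,y^n$, centred at $x$, in which the metric is uniformly equivalent to the Euclidean one. Let $\psi^i$ be the product of $y^i$ and a fixed cutoff function of $y$, equal to $1$ near $0$. In these coordinates $\cL=-\sum g^{kl}\partial_k\partial_l$, whence $\norm{\psi^i}{2}+\norm{\cL\psi^i}{\infty}\leq C$. Set $u^i=\e^{-t\cL}\psi^i$. By \eqref{f: gradient},
$$
\norm{\nabla(u^i-\psi^i)}{\infty}\leq\int_0^t\norm{\nabla\e^{-s\cL}\cL\psi^i}{\infty}\wrt s\leq C\sqrt t.
$$
Fix $t$ so small that the $\nabla u^i(x)$ form a basis whose dual basis is uniformly bounded. By assumption $\norm{\nabla^du^i}{2}\leq C$ for every $d$. Iterating the first order Sobolev inequalities in the charts, together with Kato's inequality $|\nabla|T||\leq|\nabla T|$, we get $\norm{\nabla^du^i}{\infty}\leq C$ for every $d$. By the Ricci identity $\nabla^j(\Rm\cdot\nabla u^i)$ is bounded. It is the sum of $(\nabla^j\Rm)\cdot\nabla u^i$ and of terms containing lower derivatives of $\Rm$. By induction on $j$, $|\nabla^j\Rm(x)|\leq C$.

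We turn to (ii). The case $b>0$ is covered by (i). On $\BR^k\times Y$
$$
|\nabla^du|^2=\sum_j\binom dj\,\big|\nabla_{\BR^k}^{d-j}\nabla_Y^ju\big|^2.
$$
If $Y$ is compact, then $\norm{\nabla^jv}{2}\leq C\,\norm{\cL^{j/2}v}{2}$ on $Y$. By Plancherel's theorem every $\cR^d$ is bounded on $L^2(M)$, and Theorem~\ref{t: all orders} applies.

Suppose now that some $\cR^d$ with $d\geq 2$ is bounded on $L^p$. By Theorem~\ref{t: convex} so is $\cR^2$. Call a function \emph{affine} if its Hessian vanishes. A nonconstant affine function splits off a line isometrically. Hence $M=\BR^k\times Y$, where every affine function on $Y$ is constant. Isometries of $M$ preserve this splitting, so $Y$ is cocompact. Assuming that $Y$ is noncompact, we must show that $b>0$. Note that $b$ is also the bottom of the spectrum of $Y$.

Testing $\cR^2$ on $\varphi(x/R)\,v(y)$ and letting $R\to\infty$, we see that
\begin{equation}\label{f: CZ on Y}
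\norm{\nabla^2v}{p}\leq C\,\norm{\cL v}{p}\qquad\forall v\in C_c^\infty(Y).
\end{equation}
Exhaust $Y$ by bounded connected smooth domains. An affine function on such a domain is determined by its $1$-jet at a base point, so the corresponding spaces of jets decrease and stabilise. Thus a sufficiently large domain $O$ carries no nonconstant affine function. By Rellich's theorem $\norm{\nabla v}{L^p(O)}\leq C\,\norm{\nabla^2v}{L^p(O)}$. We cover $Y$ by translates of $O$ with bounded overlap, and deduce from \eqref{f: CZ on Y} that $\norm{\nabla v}{p}\leq C\,\norm{\cL v}{p}$. Consequently
$$
|\langle\varphi,\cL v\rangle|\leq C\,\norm{\nabla\varphi}{p'}\norm{\cL v}{p}
\qquad\forall\varphi\in W^{1,p'}(Y).
$$
The volume of $Y$ is infinite, and harmonic functions in $L^{p'}$ are constant \cite{Ya}. Hence the functions $\cL v$ are dense in $L^p(Y)$, and
\begin{equation}\label{f: Poincare}
\norm{\varphi}{p'}\leq C\,\norm{\nabla\varphi}{p'}\qquad\forall\varphi\in W^{1,p'}(Y).
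\end{equation}
If $b=0$, then Cheeger's inequality provides bounded smooth domains $O_l$ such that $|\partial O_l|=o(\mu(O_l))$. Set $\varphi_l=\e^{-\cL}\mathbf{1}_{O_l}$. As in \cite{Le}, \eqref{f: gradient} implies that
$$
\norm{\nabla\varphi_l}{\infty}\leq C,\qquad
\norm{\nabla\varphi_l}{1}+\norm{\varphi_l-\mathbf{1}_{O_l}}{1}\leq C\,|\partial O_l|.
$$
So $\norm{\nabla\varphi_l}{p'}^{p'}=o(\mu(O_l))$, whereas $\norm{\varphi_l}{p'}^{p'}\sim\mu(O_l)$. This contradicts \eqref{f: Poincare}.
\end{proof}

\section{Unboundedness of Riesz transforms on surfaces of revolution}\label{s: negative}

Here we show that neither condition in \eqref{f: range} can be relaxed. Given $\alpha>2$ and $\beta>0$, choose a smooth positive function $\omega$ on $\BR$ such that
$$
\omega(r)=r^{\alpha-1}\quad\text{for }r\geq 1,\qquad
\omega(r)=|r|^{-\beta-1}\quad\text{for }r\leq-1.
$$
Denote by $\Sigma_{\alpha,\beta}$ the cylinder $\BR\times S^1$ with the complete metric $\mathrm{d}r^2+\omega(r)^2\,\mathrm{d}\theta^2$. It has a large end and a cusp. The large end carries bounded harmonic functions, an obstruction which is familiar for $d=1$ \cite{CD,CCH}. The cusp creates an obstruction for $p$ near $1$, which affects only orders $d\geq 3$.

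\begin{theorem}\label{t: surface}
On $\Sigma_{\alpha,\beta}$ the transform $\cR^d$ is
\begin{enumerate}
\item[(i)] bounded on $L^p$ if $d\geq 2$, $dp<\alpha$ and $(d-2)p'<\beta$;
\item[(ii)] unbounded on $L^p$ if $dp>\alpha$ or $(d-2)p'>\beta$.
\end{enumerate}
\end{theorem}

Statement (v) of the Introduction follows by taking $\alpha$ slightly larger than $mq$ and $\beta$ slightly larger than $(m-2)q'$. The proof uses the following inequalities of Hardy type, in which $\jr=(1+r^2)^{1/2}$.

\begin{lemma}\label{l: Hardy}
Suppose that $s\geq 0$, $(s+2)p<\alpha$ and $sp'<\beta$. Then
$$
\norm{\jr^{-s-2}u}{p}\leq C\,\norm{\jr^{-s}\cL u}{p}
\qquad\text{and}\qquad
\norm{\jr^{-1}v}{p}\leq C\,\norm{\nabla v}{p}
$$
for all $u$ in $\Dom(\cL_p)$ and $v$ in $W^{1,p}(\Sigma_{\alpha,\beta})$.
\end{lemma}

\begin{proof}
Set
$$
\psi(r)=\int_r^\infty\frac{\mathrm{d}t}{\omega(t)}\qquad\text{and}\qquad V(r)=\jr\,\omega(r),
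$$
so that $\psi\asymp\jr^2/V$. The area is infinite, hence $\e^{-t\cL}u\to 0$ in $L^p$. Therefore $|u|\leq\cG|\cL u|$, where $\cG$ is the minimal Green operator. It is the increasing limit of the Dirichlet Green operators of $[-R,R]\times S^1$, and so it acts on functions of $r$ by
$$
\cG h(r)=\int_\BR\psi\big(\max(r,t)\big)\,h(t)\,\omega(t)\wrt t.
$$
Since $\cG$ is positive and commutes with rotations, Young's inequality on $S^1$ reduces the first estimate to the boundedness of $\jr^{-s-2}\cG\jr^s$ on functions of $r$.

Substitute $r=\sinh x$ and $t=\sinh y$, and multiply functions by $V^{1/p}$. We obtain an operator on $L^p(\BR,\mathrm{d}x)$ whose kernel is comparable to $P_1(x)/P_1(y)$ for $x<y$, and to $P_2(y)/P_2(x)$ for $x>y$, where
$$
P_1=\jr^{-s-2}V^{1/p},\qquad P_2=\jr^sV^{1/p'}.
$$
Now
$$
P_1(x)\asymp\begin{cases}\e^{(\alpha/p-s-2)x}&x>0\\ \e^{(\beta/p+s+2)x}&x<0,\end{cases}
\qquad
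P_2(x)\asymp\begin{cases}\e^{(\alpha/p'+s)x}&x>0\\ \e^{(\beta/p'-s)x}&x<0.\end{cases}
$$
All four rates are positive. Thus the kernel is at most $C\e^{-\delta|x-y|}$ for some $\delta>0$, and the operator is bounded.

For the second estimate, note that $\liminf_{r\to\infty}|v(r,\theta)|=0$ for almost every $\theta$, so that $|v(r,\theta)|\leq\int_r^\infty|\partial_tv(t,\theta)|\wrt t$. The same substitution leads to the kernel $P(x)/P(y)$ on $\{x<y\}$, where $P=\jr^{-1}V^{1/p}$. It decays exponentially because $p<\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t: surface}]
Fix $r_0$ and set $\tau=\langle r_0\rangle$. On the universal cover of the surface, use the coordinates defined by $r=r_0+\tau y_1$ and $\theta=\tau y_2/\omega(r_0)$. The metric becomes
$$
\tau^2\big(\mathrm{d}y_1^2+h(y_1)^2\,\mathrm{d}y_2^2\big),\qquad h(y_1)=\omega(r_0+\tau y_1)/\omega(r_0).
$$
For $|y_1|\leq 1/2$ the functions $h$ and $1/h$, and all their derivatives, are bounded uniformly in $r_0$. So the interior $L^p$ estimates for powers of $\cL$ hold uniformly on the unit squares of this strip. We raise them to the power $p$, integrate over the translations in $y_2$ through one period, and sum over a family of $r_0$ whose strips have bounded overlap and whose middle halves cover the surface. We obtain
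\begin{align*}
\norm{\nabla^du}{p}&\leq C\big(\norm{\cL^lu}{p}+\norm{\jr^{-d}u}{p}\big)&&\text{if }d=2l,\\
\norm{\nabla^du}{p}&\leq C\big(\norm{\nabla\cL^lu}{p}+\norm{\jr^{-1}\cL^lu}{p}+\norm{\jr^{-d}u}{p}\big)&&\text{if }d=2l+1.
\end{align*}
Under the assumptions in (i), Lemma~\ref{l: Hardy} applies for $0\leq s\leq d-2$. If $d=2l$, then $l$ applications give $\norm{\jr^{-d}u}{p}\leq C\,\norm{\cL^lu}{p}$, which proves (i) for even $d$. If $d=2l+1$, then we get
$$
\norm{\jr^{-d}u}{p}\leq C\,\norm{\jr^{-1}\cL^lu}{p}\leq C\,\norm{\nabla\cL^lu}{p}.
$$
By the even case $\cR^2$ is bounded on $L^p$, and by Theorem~\ref{t: convex} so is $\cR^1$. Hence $\norm{\nabla\cL^lu}{p}\leq C\,\norm{\cL^{d/2}u}{p}$, and (i) is proved.

For (ii), suppose that $\cR^d$ is bounded on $L^p$. By the moment inequality for fractional powers,
\begin{equation}\label{f: moment}
\norm{\nabla^du}{p}^2\leq C\,\norm{u}{p}\,\norm{\cL^du}{p}\qquad\forall u\in\Dom(\cL_p^d).
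\end{equation}
The metric equals $\omega^2(\mathrm{d}\psi^2+\mathrm{d}\theta^2)$, so that $\e^{-\psi}\cos\theta$ and $\psi$ are harmonic. Neither is annihilated by $\nabla^d$, because neither is a polynomial in $r$ along the geodesic $\theta=0$. Choose a smooth function $\zeta$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, and set
$$
u_R=\zeta(r/R)\,\e^{-\psi(r)}\cos\theta,\qquad v_R=\zeta(|r|/R)\,\psi(r).
$$
For $k\geq 1$ and large $R$, the function $\cL^ku_R$ is $O(R^{-2k})$ and is supported in $\{R\leq r\leq 2R\}$, a set of area $O(R^\alpha)$. The function $\cL^kv_R$ is $O(R^{2-\alpha-2k})$ on the same set. It is $O(R^{2+\beta-2k})$ on $\{-2R\leq r\leq-R\}$, which has area $O(R^{-\beta})$, and vanishes elsewhere. Hence
$$
\norm{\cL^ku_R}{p}\leq C\,R^{\alpha/p-2k},\qquad
\norm{\cL^kv_R}{p}\leq C\,R^{2+\beta/p'-2k}.
$$
A direct integration shows that these bounds hold also for $k=0$. In particular $u_R$ and $v_R$ are in $\Dom(\cL_p^d)$, and \eqref{f: moment} gives
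$$
\norm{\nabla^du_R}{p}\leq C\,R^{\alpha/p-d},\qquad
\norm{\nabla^dv_R}{p}\leq C\,R^{\beta/p'-(d-2)}.
$$
On any compact set, $u_R=\e^{-\psi}\cos\theta$ and $v_R=\psi$ for large $R$. Thus the left hand sides stay away from $0$ as $R\to\infty$. We conclude that $dp\leq\alpha$ and $(d-2)p'\leq\beta$, as required.
\end{proof}

\end{document}
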